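\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{{\LARGE\sf Universality without Monotonicity:\\
Cardy's Formula for Noisy Symmetric Cellular Automata}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider site percolation on the triangular lattice in a finite-range random
environment that is bounded away from $0$ and $1$ and is symmetric under spin
flip, a threefold rotation and a reflection. We prove Cardy's formula, quenched
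and annealed, for every such model. In particular it holds, at every finite time,
for every symmetric probabilistic cellular automaton with positive transition
probabilities started from critical percolation. The dependence may be
arbitrarily strong and of either sign. No FKG inequality, box-crossing estimate
or small parameter is assumed.
\end{abstract}

\section{Introduction}

According to the universality hypothesis, the large-scale behavior of a critical
system does not depend on the details of its short-range interactions. For planar
percolation this makes a sharp prediction. Every isotropic critical model with
short-range dependence should have the crossing probabilities computed by
Cardy~\cite{cardy}, which Smirnov~\cite{smirnov} established for independent site
percolation on the triangular lattice $\T$.

Camia, Newman and Sidoravicius~\cite{cns} tested the prediction on the dependent
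models obtained by applying a cellular automaton to critical percolation. They
found automata that barely move the large cluster boundaries, so that the scaling
limit is inherited from the initial state. The same mechanism applies to
non-essential enhancements~\cite{camia}. A typical automaton, however, cuts and
joins clusters at a positive density of places. Its output can then resemble its
input only in distribution, and the mechanism is lost.

Other proofs of Cardy's formula rest on an exact microscopic color-switching
identity. Chayes and Lei~\cite{cl} designed dependent models that retain the one
used by Smirnov. Beffara~\cite{beffara} described the difficulties that appear on
other lattices. These were overcome for Voronoi percolation in a recent
manuscript of OpenAI~\cite{openai}, which also reports a proof for bond
percolation on $\mathbb Z^2$. In the Voronoi model the graph is random, but the
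colors are still independent fair coins.

In this paper we treat local rules with no special structure. Take \emph{any}
finite-range automaton that respects spin flip and the symmetries of $\T$, apply
it to critical percolation, and let each output spin be wrong with an arbitrarily
small probability. We show that the result obeys Cardy's formula. The rule may be
a majority, a minority, a parity check or a frustrated mixture of these. For
models without positive association even box-crossing estimates are delicate; see
\cite{bg} for a perturbative result.

The proof builds on two earlier works. From Khristoforov and Smirnov~\cite{ks} we
take an observable defined by a boundary path that ends at a defect. From
\cite{openai} we take the following ideas, developed there for independent fair
colors. The number of loops in the presence of two defects is a scalar product
indexed by certain circuits, called rims. A cyclic symmetry of three strands
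makes certain vectors orthogonal for this product. Stationarity then makes sums
around large closed rims small, and this information can be transported by gluing
rims together.

Two new steps are needed here. First, our models have no microscopic three-strand
identity. We replace it by an expansion of the increments of the observable in
mesoscopic ``probes.'' Second, we prove that the probes have at most one complex
degree of freedom at large scales, by showing that they have the same period
around all the rims that wind around a cylinder. The Cauchy--Riemann equation
then follows from the threefold symmetry.

Section~\ref{def} contains the definitions and the statements, and
Section~\ref{proofs} the proofs. Section~\ref{last} gives examples and lists what
is left open.

\section{Definitions and results} \label{def}

We identify the sites of $\T$ with the faces of the hexagonal lattice $\HH$, and
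write $\omega=e^{2\pi i/3}$. Fix a group $\mathbb G$ generated by the rotation
through $2\pi/3$ about the origin and one reflection of $\T$ that fixes the
origin.

\subsection{The dynamics and the percolation models}

Let $(\xi_x)_{x\in\T}$ be i.i.d.\ variables with values in a standard Borel
space, and let $\iota$ be an involution of that space which preserves their law.

\begin{definition}
A {\bf symmetric environment} is a field $p_x=\varphi((\xi_{x+y})_{|y|\le r})$,
where $r<\infty$ and the measurable function $\varphi$ takes values in
$[\varepsilon,1-\varepsilon]$ for some $\varepsilon>0$, is invariant under the
action of $\mathbb G$ on its arguments, and satisfies
$\varphi(\iota\xi)=1-\varphi(\xi)$.
\end{definition}

Given independent uniform variables $U_x\in[0,1]$, set $\sigma_x=+1$ if
$U_x\le p_x$ and $\sigma_x=-1$ otherwise. We write $\zeta_x=(\xi_x,U_x)$ and
$\iota\zeta_x=(\iota\xi_x,1-U_x)$. The joint, or {\bf annealed}, law is $\PP$.
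The {\bf quenched} law $\PP^\xi$ is the conditional law given $\xi$. Notice that
$\PP^\xi$ is a product measure with no symmetries, while $\PP$ is symmetric but
need not be positively associated.

A {\bf probabilistic cellular automaton} updates all the spins simultaneously.
Given the past, the spins $\sigma^{n+1}_x$ are independent and are $+1$ with
probabilities $f((\sigma^n_{x+y})_{|y|\le r})$. We call it {\bf symmetric} if $f$
is $\mathbb G$-invariant and $f(-\sigma)=1-f(\sigma)$, and {\bf noisy} if
$0<f<1$.

\subsection{Crossing events}

A {\bf quad} $\mathcal Q$ is a bounded Jordan domain with four boundary points
$a,b,c,d$ in counterclockwise order. Map it conformally to the upper half-plane
so that these points go to $0,x,1,\infty$, and put
\[
\operatorname{Cardy}(\mathcal Q)=
\frac{\int_0^x[u(1-u)]^{-2/3}\,du}{\int_0^1[u(1-u)]^{-2/3}\,du}.
\]
Let $\mathcal C_\delta(\mathcal Q)$ be the event that the closed plus hexagons of
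$\delta\T$ contain a path, in the closure of the domain, from the arc $ab$ to the
arc $cd$.

\subsection{Main results}

\begin{theorem} \label{thm}
For every symmetric environment and every quad $\mathcal Q$,
\[
\lim_{\delta\to0}\PP^\xi(\mathcal C_\delta(\mathcal Q))
=\operatorname{Cardy}(\mathcal Q)\quad\text{in probability}.
\]
In particular $\PP(\mathcal C_\delta(\mathcal Q))$ has the same limit.
\end{theorem}

\begin{corollary} \label{cor}
Start a noisy symmetric probabilistic cellular automaton from independent fair
spins. For every finite $n$, the crossing probabilities of $\sigma^n$ converge to
Cardy's formula in every quad.
\end{corollary}

\section{Proofs} \label{proofs}

Constants $c,C>0$ may depend on the model. Unless stated otherwise, lengths are
fixed while the mesh $\delta$ tends to $0$, and we ignore their rounding to the
lattice. The symbol $o(1)$ and the abbreviation w.h.p.\ (with probability tending
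to one) refer to this limit. We write $f\lesssim g$ for
$\limsup_{\delta\to0}f\le Cg$.

\subsection{Box crossings and arms}

We begin with a substitute for the annealed FKG inequality. The use of the
Efron--Stein inequality in the environment comes from~\cite{agmt}.

\begin{lemma} \label{weakfkg}
Let $A$ be an increasing event depending on finitely many spins, let
$q=\PP^\xi(A)$, and let $I_x$ be the quenched probability that $x$ is pivotal.
\begin{enumerate}
\item $\Var q\le C\,\EE\sum_xI_x^2$.
\item For all $a,\eta>0$ there is $a'>0$, independent of $A$, such that
$\PP(A)\ge a$ implies $\PP(q\ge a')\ge1-\eta$.
\end{enumerate}
Hence, if a bounded number of such events have annealed probabilities bounded
below, so does their intersection.
\end{lemma}

\begin{proof}
Changing $\xi_y$ changes boundedly many $p_x$, within
$[\varepsilon,1-\varepsilon]$. It therefore changes every quenched probability by
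a bounded factor, and changes $q$ by at most $C\sum_{|x-y|\le r}I_x$. The
Efron--Stein inequality gives the first claim.

Let $S=\sum_xI_x(\sigma_x-\EE^\xi\sigma_x)/\|I\|_2$. Then
$\EE^\xi[S;A]\ge c\|I\|_2$. By the inequalities of Jensen and Hoeffding,
$\EE^\xi[S\mid A]\le C\psi$, where $\psi=\sqrt{\log(e/q)}$. Thus
$\|I\|_2\le Cq\psi$, and Efron--Stein gives
\[
\Var\psi\le C\,\EE\big[\|I\|_2^2/(q\psi)^2\big]\le C.
\]
If $\PP(A)\ge a$, then $q\ge a/2$ with probability at least $a/2$. So $\EE\psi$
is bounded in terms of $a$, which proves the second claim. The last one follows
from Harris' inequality for $\PP^\xi$.
\end{proof}

\begin{proposition} \label{rsw}
For every aspect ratio there is $c>0$ such that any rectangle of that aspect
ratio has, w.h.p., quenched probability at least $c$ of a plus crossing in the
long direction. Moreover $\Var\PP^\xi(\mathcal C_\delta(\mathcal Q))\to0$ for
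every quad.
\end{proposition}

\begin{proof}
In this proof we use lattice units, put $n=1/\delta$, and take the mirror of
$\mathbb G$ to be vertical. By duality in a rhombus, spin flip and rotation, a
rectangle of width $cn$ and height $Cn$ has a horizontal plus crossing with
annealed probability at least $c$. We double its width by adapting Smirnov's
reflection argument (see~\cite{werner}).

Let $R=[-a,a]\times[0,b]$. Condition on the highest plus crossing of
$[-a,-2r-10]\times[0,b]$ being $g$. This event depends on the set $S$ of sites on
or above $g$ in that rectangle. Extend $g$ horizontally to a path $\hat g$ ending
on the axis, and let $\hat g'$ be its mirror image. Let $O$ be the part of $R$
below $\hat g\cup\hat g'$, and let $J,J'$ be the left and right halves of the
rest of $\partial O$. Either a plus path in $O$ joins $\hat g$ to $J'$, or a
minus path joins $\hat g'$ to $J$. By symmetry, the first event has unconditional
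probability at least $1/2$.

Let $V$ be the $(2r+1)$-neighborhood of $S\cup\hat g$. The spins outside $V$ are
independent of the conditioning. So, with conditional probability at least $1/2$,
they contain a (possibly empty) plus path in $O$ from $J'$ to $V$. Since $S$ is
far from the axis, a shortest segment from the end of this path to $S\cup\hat g$
ends on $\hat g$. Making $O(1)$ sites of $V\setminus S$ plus now joins $J'$ to
the left side of $R$. Given $\xi$ and the other $U_x$, this has probability at
least $\varepsilon^C$. The resulting connection and its mirror image together
give a crossing of $R$, so Lemma~\ref{weakfkg} completes the doubling.

By rotations and Lemma~\ref{weakfkg}, crossings of all rectangles, and circuits
in annuli, have annealed probabilities bounded below in terms of their shape. Fix
a small $\eta$. With probability at least $1-\eta$, a dyadic annulus has quenched
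probability at least $c(\eta)$ of containing a minus circuit. Well separated
annuli are independent. A union bound shows that, w.h.p., every site in a box of
side $Cn$ has quenched probability at most $n^{-c}$ of a plus arm of length
$\sqrt n$.

A crossing of a quad is decided by exploring the plus clusters that meet a
uniformly shifted grid of mesh $cn$. W.h.p., every site has quenched probability
at most $n^{-c}$ of being revealed. As in~\cite{ss}, the variables
$Y_x=(\sigma_x-\EE^\xi\sigma_x)\mathbf 1\{x\text{ is revealed}\}$ are orthogonal,
and $I_x\le C\EE^\xi[Y_x;A]$ for the crossing event $A$. So
$\sum I_x^2\le Cn^{-c}$ w.h.p., and this sum is always bounded.
Lemma~\ref{weakfkg} gives the variance statement. Together with the annealed
bound, it gives the first statement.
\end{proof}

We shall use the following consequences, for an annulus of radii $a<b$.

\begin{enumerate}
\item[(A1)] A monochromatic arm has probability $\lesssim(a/b)^c$. The maximal
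number $N$ of disjoint arms has an exponential tail, uniformly in small $\delta$,
with a rate that tends to infinity with $b/a$.
\item[(A2)] Five disjoint arms with signs $+-+-+$ have probability
$\lesssim(a/b)^2$. Six arms with signs $+-+-+-$ or $++-++-$ have probability
$\lesssim(a/b)^{2+c}$.
\item[(A3)] Three alternating arms in a half-plane have probability
$\lesssim(a/b)^2$.
\end{enumerate}

The same bounds hold with the signs reversed. For the tail in (A1), note that by
planarity $Ck$ disjoint arms include $k$ at mutual lattice distance more than
$2r$, and apply Reimer's inequality to $\zeta$ (see~\cite{agh}). The five-arm
bound and (A3) are the classical universal arm
estimates~\cite{kesten,nolin,werner}. Their proofs, by arm separation and
counting, use a product measure and box crossings of finitely many rectangles.
Without translation invariance, they bound by a constant the sum of the
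probabilities over $(b/a)^2$ translates of the event, spaced at distance of order
$a$. By Proposition~\ref{rsw} this applies w.h.p.\ to $\PP^\xi$, and averaging
over $\xi$ gives the stated bounds (compare~\cite{vanneuville}). The sixth arm
costs a factor $(a/b)^c$, by Reimer's inequality for $\PP^\xi$.

In particular, w.h.p.\ no point of a bounded region has six such arms from
distance $O(\delta)$ to a fixed distance. Likewise, no point of the boundary of a
fixed polygon has three alternating arms inside it. Below, $N$ denotes a count as
in (A1), or a bounded sum of such counts.

We also use {\bf forcing}. Let $A$ be a decreasing event that depends on the
spins in a set $O$ and has $\PP^\xi(A)\ge c$. By Harris' inequality and
Strassen's theorem, we can change the $U_x$, $x\in O$, so that spins only
decrease and the new configuration has law $\PP^\xi(\cdot\mid A)\le
c^{-1}\PP^\xi$. By Proposition~\ref{rsw}, we can w.h.p.\ force in this way a
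minus circuit in any fixed polygonal annulus.

\subsection{Rims and twists}

An edge of $\HH$ is {\bf occupied} if it separates opposite spins. The occupied
edges form disjoint loops. The next notion is from~\cite[Section~2]{openai}.

\begin{definition}
Remove from $\HH$ the vertices that touch a cluster $W$. Each remaining component
$C$ is bounded by a simple circuit $P$ of $\T$, whose sign is opposite to that of
$W$. We orient $P$ with $C$ on its left and call it a {\bf rim}.
\end{definition}

Equivalently, $C$ is a component of the graph obtained by removing the vertices
of an occupied loop. A monochromatic circuit with an opposite spin on its right
is a rim if and only if no path of its own sign joins two of its sites through
its right side. So \emph{being a rim does not depend on the spins on the left}. A
directed edge lies on at most one rim. By Menger's theorem, at most $CN$ rims
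cross an annulus.

We say that $P$ {\bf returns} at $(z;a,b)$ if it crosses the annulus of center
$z$ and radii $a,b$ at least four times. Each sector on the right of $P$ between
two crossings contains an arm of the opposite sign. So a return produces six arms
as in (A2). If there is no return, then $P\cap B(z,a)$ lies in a single arc of
$P$ contained in $B(z,b)$.

We work on three surfaces: the plane, a cylinder of circumference $\ell$, and a
{\bf completed polygon} $\widehat\Omega$. To obtain the last one, take a polygon
$\Omega$ with boundary points $u_0,u_1,u_2$ in counterclockwise order. Join these
to a new vertex $\infty$ by three edges, called spokes. Give the three exterior
faces independent fair spins. A rim that uses an exterior face has infinite
diameter by convention.

Let $\pi$ be a path in $\HH$, the {\bf cut}, between vertices $z$ and $w$. The
model with {\bf twists} at $z,w$ is defined as follows. In computing $p_x$, apply
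$\iota$ to each $\xi_y$ that is reached from $x$, within lattice distance $r$, by
crossing $\pi$ an odd number of times. This is unambiguous unless $x$ is within
lattice distance $r+1$ of a twist, and there we set $p_x=1/2$. Compute the spins
and the occupied edges, and then reverse the state of the edges of $\pi$. The
twists now have odd degree. If one has degree three, join two of its edges at
random. The result consists of loops and one {\bf defect path} from $z$ to $w$.

Two cuts differ by the boundary of a set of faces. Applying $\iota$ to $\zeta$ on
that set turns one construction into the other. Therefore the law of the edges
does not depend on the cut. In a simply connected region away from the twists it
is the untwisted law. We write $\EE_{z,w}$ for the twisted expectation, or
$\EE_z$ if the second twist is understood or irrelevant. An occupied path across
an annulus is a {\bf leg}.

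\begin{lemma} \label{legs}
In an annulus of radii $a<b$ centered at a twist, the probability of at least
three legs is $\lesssim(a/b)^c$. The probability of at least five is
$\lesssim(a/b)^{7/4}$.
\end{lemma}

\begin{proof}
Suppose that there are five legs. Restrict four of them to crossings of the
annulus of radii $2a,b/2$. If the $O(\delta)$-neighborhood of these four paths
surrounds the twist, then it bridges the fifth leg. Three long strands then meet
a ball of radius $O(\delta)$, which by (A2) w.h.p.\ does not happen.

Otherwise some cut avoids this neighborhood, so the four paths have the same
probability of being occupied in the untwisted model. There they produce five
arms as in (A2), because the sector containing the cut has disjoint arms along
its two sides. Summing over quadruples gives the bound
$C\EE[N^4;\text{five arms}]$, and H\"older's inequality concludes. For three
legs, use two paths and one arm.
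\end{proof}

Fix a constant $\rho$ much larger than $r$. A {\bf cell} is a pair
$\kappa=(P,V)$, where $P$ is a rim and $V$ is a component of the part of $C$ at
distance more than $\rho\delta$ from $P$. In $\widehat\Omega$ the distance is
measured from the part of $P$ in $\Omega$. The same definition applies to the
loops of a twisted configuration.

\begin{lemma} \label{thick}
Put twists at fixed distinct points $z,w$, and fix $a>0$. W.h.p., every loop of
diameter at least $a$ has a cell containing both twists. Similarly, in
$\widehat\Omega$ with twists at $z,\infty$ and all three spokes occupied, suppose
that the defect path from $z$ reaches $u_j$. Then w.h.p.\ the loop through the
other two spokes has a cell containing $z$ and $u_j$.
\end{lemma}

\begin{proof}
The defect path shows that its two ends are in the same component $C$. By
Lemma~\ref{legs}, we may assume that the loop stays at a small fixed distance
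from the twists in the bulk. Suppose that the ends are not in one cell. Then the
defect path crosses a segment of length $O(\delta)$ that either joins $P$ to
$\partial\Omega$, or divides $P$ into two macroscopic arcs. In the bulk, the loop
and the defect path give six legs around this segment. Near $\partial\Omega$ they
give at least four, hence three alternating arms in $\Omega$. Both are excluded
by (A1)--(A3).
\end{proof}

In the untwisted plane or cylinder, (A2) shows in the same way that two fixed
points on the left of a macroscopic rim are w.h.p.\ in the same cell.

\subsection{Probes}

Fix a large number $K$. For a twist at $z$ and a size $R$, let $D\subset D^+$ be
the regular hexagons of center $z$ and radii $2R/K$ and $R/2$. Call $B(z,R/K)$
the core. Follow all the strands that enter $D^+$ until they leave it or hit $D$.
Let $\mathcal A$ be generated by this exploration and by the $\xi_x$ in $B(z,R)$
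outside the core. These data have the same law wherever the twist is placed well
inside the core.

An odd number of strands hit $D$. If there are three, number them
counterclockwise by $\mathbb Z/3$. One of them, with index $J$, is joined to the
twist inside $D^+$, and the other two are joined to each other. Put
$\pi_j=\PP_z(J=j\mid\mathcal A)$. The scale $R$ is {\bf good} if there is one
such leg, or if there are three and $\min_j\pi_j\ge\eta$.

\begin{lemma} \label{good}
One can choose $K$ and $\eta>0$ so that a scale is bad with probability at most
$\theta=K^{-3/2}$ whenever $R/\delta$ is large enough.
\end{lemma}

\begin{proof}
By Lemma~\ref{legs}, five legs have probability at most $\theta/3$ if $K$ is
large. By (A3), and (A1) at the corners, the tips of three legs on $\partial D$
are at mutual distances at least $c(K)R$, except with probability $\theta/3$.

Suppose that the tips are separated and fix $j$. Consider small circuits around
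tips $j+1$ and $j+2$, joined by a path in $D$ along the arc of $\partial D$ that
avoids tip $j$. Give them the sign of the two explored boundary arcs adjacent to
leg $j$. Their unexplored part connects these two arcs and forces $J=j$. The
construction takes place in a simply connected region avoiding the twist, and the
unexplored spins are independent given $\xi$. By Proposition~\ref{rsw} and
Harris' inequality, it has w.h.p.\ quenched conditional probability at least
$c'(K)$. Average over the environment in the core, and take $\eta=c'(K)/2$.
\end{proof}

\begin{definition}
A {\bf probe} of size $R$ at $z$ is a variable $h=d_J/\pi_J$, set to zero unless
the scale is good and has three legs. Here the $d_j$ are $\mathcal A$-measurable
weights attached to the legs, independent of the choice of cut, with
$|d_j|\le1$ and $d_{j+1}=\omega^{-1}d_j$.
\end{definition}

Thus $|h|\le1/\eta$. If the $f_j$ depend only on $\mathcal A$, on the edges
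outside $D^+$ and on $\zeta$ outside $B(z,R)$, then
\begin{equation} \label{action}
\EE_z[h f_J]=\EE_z\sum_jd_jf_j .
\end{equation}

Now take $\widehat\Omega$ with twists at $z$ and $\infty$, and condition on the
three spokes being occupied. This event has probability $1/4$ and concerns only
the exterior faces. Let $X=\omega^j$ if the defect path from $z$ reaches $u_j$.
Following~\cite{ks}, define
\[
F^\delta(z)=\EE_zX=\sum_j\omega^jF^\delta_j(z),\qquad
F^\delta_j(z)=\PP_z(X=\omega^j).
\]

\begin{lemma} \label{expansion}
Let $s>0$ and $R_n=2sK^{n+1}$. For small $\delta$ there are probes $h_n^\pm$ of
size $R_n$, the same up to translation at all translates of $z$, such that
\[
\sum_{k=0}^2\omega^{\pm k}F^\delta(z+s\omega^k)
=\sum_{n<n_0}3\theta^n\,\EE_z[h^\pm_nX]+O(\theta^{n_0})
\]
whenever $B(z,R_{n_0})\subset\Omega$. Rotation through $2\pi/3$ about $z$
multiplies the $h_n^+$ by one nontrivial cube root of unity and the $h_n^-$ by
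the other.
\end{lemma}

\begin{proof}
Use the scales $R_n$ centered at $z$ for all three positions of the twist, and
split according to the first good scale. Goodness is independent from scale to
scale, and its law does not depend on $k$. The case of no good scale contributes
$O(\theta^{n_0})$. If the first good scale has one leg, then $X$ does not depend
on what is inside, and the terms cancel.

If the first good scale is $R_n$ and has three legs, then $X=f_J$ with $f$ as in
\eqref{action}. The contribution is $\EE_z\sum_je_jf_j$, where
\[
e_j=\sum_k\omega^{\pm k}\,
\PP_{z+s\omega^k}(J=j,\text{ all earlier scales bad}\mid\mathcal A).
\]
We have $\sum_je_j=0$ and $|e_j|\le3\theta^n$. If two of the legs are joined
outside, then $f$ is constant. Otherwise they lead to the three spokes in cyclic
order, so $f_{j+1}=\omega f_j$. In both cases the sum is unchanged when $e_j$ is
replaced by $\frac13\sum_m\omega^me_{j+m}$. Dividing this by $3\theta^n$ gives
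the weights of a probe. A rotation permutes the three positions cyclically, which
gives the last claim.
\end{proof}

\subsection{A scalar product}

Fix two probes whose sizes are fixed and at most one. Place a copy of the pair at
each point of a triangular lattice $\Lambda$ of spacing $3$. In $\widehat\Omega$
we use only the points in a compact subset of $\Omega$. We regard the pair at $z$
as a column vector $h_z\in\mathbb C^2$. The {\bf horizon} $\lambda$ is $\infty$
in the plane and $\ell/10$ on the cylinder. In $\widehat\Omega$ it is half the
distance from the compact subset to $\partial\Omega$. All the estimates below are
uniform in the weights $d_j$.

For a circuit $P$, let $\mathcal G_P$ be generated by the $U_x$ on $P$ and on its
right, and by the $\xi_x$ within lattice distance $r$ of these sites. For a cell
$\kappa=(P,V)$ and $z,y\in V$ with $|y-z|>2$, set
\[
a_{z\to y}(\kappa)=\EE\big[h_z(\zeta\text{ twisted along }\pi)\mid
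\mathcal G_P\big],
\]
where $\pi$ is a cut from $z$ to $y$ in $V$. Two such cuts bound a set of faces
whose variables are independent of $\mathcal G_P$. So the choice of $\pi$ does
not matter.

\begin{lemma} \label{local}
Let $t\ge3$ and suppose that $P$ does not return at $(z;2,t)$. Then $a_{z\to y}$
is the same for all $y\in V$ with $|y-z|\ge2t$. It depends only on $\zeta$ in
$B(z,1)$ and on the component of $z$ in $C\cap B(z,3t)$.
\end{lemma}

\begin{proof}
Let $P'\subset B(z,t)$ be an arc of $P$ containing $P\cap B(z,2)$. Let $S_1$ be
the union of $B(z,3/2)$ and the $\rho\delta$-neighborhood of $P'$. Let $S_2$ be
the $\rho\delta$-neighborhood of $P$, together with any exterior faces. Neither
set separates two admissible points $y,y'$, and $S_1\cap S_2$ is connected or
empty. By Janiszewski's theorem, $y$ and $y'$ are joined in
$V\setminus B(z,3/2)$. Extending a cut along such a path does not change $h_z$.
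For the second claim, stop the cut when it first reaches distance $2t$.
\end{proof}

Call $\kappa$ {\bf active} at $z$ if $z\in V$, the hexagon $D$ at $z$ is not
contained in $C$, and $\diam P\ge1/2$. In that case let $a_z(\kappa)$ be the
average of $a_{z\to y}(\kappa)$ over the vertices $y\in V$ that maximize $|y-z|$
subject to
\[
2<|y-z|\le\min(\lambda,\,2\diam P+10).
\]
If $\kappa$ is not active, or there is no such $y$, put $a_z(\kappa)=0$. These
conventions apply to each of the two coordinates. The $a_z$ are bounded, and at
most $CN$ cells are active at $z$. Define
\[
G(z,w)=\EE\sum_\kappa a_z(\kappa)a_w(\kappa)^*,\qquad
A(\kappa)=\sum_{z\in\Lambda}a_z(\kappa).
\]
Let $G^m$ be the part of $G$ that comes from rims of diameter at most $m$. Both
$G^m$ and $G-G^m$ are positive semidefinite kernels.

\begin{proposition} \label{gram}
On each of the three surfaces,
\[
|G(z,w)|\le C\min(1+|z-w|,\lambda)^{-2-c}+o(1).
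\]
\end{proposition}

\begin{proof}
We may assume that $|z-w|$ and $\lambda$ are large. Consider one entry of the
matrix, with a probe $h$ at $z$ and a probe $h'$ at $w$. Let $n$ be the number of
loops that meet both of their hexagons $D$. We first show that
\begin{equation} \label{orth}
\EE_{z,w}[h\,\overline{h'}\,n]=0 .
\end{equation}
Only configurations with three legs at each probe contribute. Outside the two
hexagons $D^+$, either one or three of the legs at $z$ are joined to legs at $w$.
In the first case $n=0$. In the second, planarity shows that leg $j$ is joined to
leg $k-j$, for some $k$. Then $n=1$ if $J'=k-J$, and $n=0$ otherwise. Applying
\eqref{action} at both probes gives
\[
\sum_jd_j\overline{d'_{k-j}}=d_0\overline{d'_0}\sum_j\omega^{k-2j}=0,
\]
which proves \eqref{orth}.

By Lemma~\ref{thick}, up to an error $o(1)$ we can replace $n$ by the number of
cells active at both points. Fix such a cell, and put the cut inside it. The
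event that $P$ is a rim is then unaffected by the twists, and belongs to
$\mathcal G_P$. Given $\mathcal G_P$, the two probes depend on disjoint sets of
independent variables. Therefore
\[
\EE\sum_{\kappa\text{ active at }z,w}
a_{z\to w}(\kappa)\,a_{w\to z}(\kappa)^*=o(1).
\]
By Lemma~\ref{local}, each term equals $a_za_w^*$ unless $P$ returns at $(z;2,t)$
or at $(w;2,t)$, where $t=\frac13\min(|z-w|,\lambda)$. By (A1), (A2) and
H\"older's inequality, the expected number of exceptions is $\lesssim t^{-2-c}$.
\end{proof}

Summing the kernel gives, for coefficients $g$ of finite support,
\begin{equation} \label{bessel}
\EE\sum_\kappa\Big|\sum_zg(z)a_z(\kappa)\Big|^2\lesssim\sum_z|g(z)|^2 .
\end{equation}

We next pass to the limit. The probes may depend on $\delta$. Along a
subsequence, the plane kernels $G(0,w)$ and $G^m(0,w)$ converge for all $w$ and
all integers $m$. Let $\Gamma$ and $\Gamma^m$ be the sums over $w$ of the limits.
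Positivity of $G-G^m$ gives $\Gamma^m\le\Gamma$. By translation invariance,
$\Gamma^{m'}-\Gamma^m$ is the limiting density, per point of $\Lambda$, of
$\sum AA^*$ over the cells with $m<\diam P\le m'$. Hence $\Gamma^m$ increases
with $m$, and
\begin{equation} \label{closed}
\Gamma^\infty:=\lim_{m\to\infty}(\Gamma-\Gamma^m)\ge0,\qquad
\gamma(m):=\sup_{m'>m}\operatorname{tr}(\Gamma^{m'}-\Gamma^m)\longrightarrow0 .
\end{equation}

If circuits of both signs surround $z$ and $w$ well within the horizon, the cells
active at these points and their values $a$ do not depend on the surface. So by
(A1), for bounded $|z-w|$, the kernels $G$ and $G^m$ of the cylinder and of
$\widehat\Omega$ approach those of the plane as $\lambda\to\infty$.

\subsection{Moments of sums along a rim}

Let $Q$ be a parallelogram of $\Lambda$ of side $t$. Let $Q^*=kQ$ be its
concentric dilation by a large constant $k$. Define $M_Q$ as the maximum of
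$|\sum_{z\in Q}a_z(\kappa)|$ over all cells of all configurations that agree with
$\zeta$ on $Q^*$. These configurations may be in the plane or on a cylinder with
$\ell\ge100kt$. Thus $M_Q$ depends only on $\zeta$ in $Q^*$.

\begin{lemma} \label{moments}
For every $\beta<\infty$, $\limsup_{\delta\to0}\|M_Q\|_\beta\le C_\beta t$.
\end{lemma}

\begin{proof}
We first show that $M_Q/t$ is tight, uniformly in $t$. Since $M_Q\le Ct^2$, we
may take $t$ large. By (A2), with probability tending to one as $t\to\infty$, no
$z\in Q\cap\Lambda$ has six arms from distance $2$ to $t/20$. On this event
Lemma~\ref{local} applies at every such $z$. By symmetry we consider only plus
rims.

Let $\zeta'$ be obtained by forcing a minus circuit in $Q^*\setminus3Q$. Let
$\Sigma$ be the largest value of $|\sum_{z\in Q}a_z|$ over the actual cells of
$\zeta$ and of $\zeta'$. By \eqref{bessel}, $\Sigma/t$ is tight.

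Take a rim in the definition of $M_Q$, with cluster $W$ and left side $C$. If $W$
does not reach $\partial Q^*$, it is a rim of $\zeta$. If $W$ does and
$C\subset3Q$, it is a rim of $\zeta'$. These two cases are bounded by $\Sigma$.

For the remaining case, let $\mathcal S$ be any set of minus clusters of $Q^*$
that join $3Q$ to $\partial Q^*$. Remove from $\HH\cap3Q$ the vertices touching
them. Call a remaining component $Z$ a corridor if it reaches $\partial(3Q)$ and
its boundary comes within distance one of $Q$. The sum over our rim is a sum of
at most $CN$ terms $A(Z)$. Here $A(Z)$ is the sum over $z\in Q\cap Z$ of the
local values of Lemma~\ref{local}, computed with any fixed rule for choosing the
cuts. There are at most $CN2^{N'}$ pairs $(\mathcal S,Z)$, where $N'$ counts arms
across $Q^*\setminus3Q$. By (A1), this number has a bounded second moment if $k$
is large.

Neither the occurrence of $(\mathcal S,Z)$ nor the value $A(Z)$ depends on the
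$U_x$ in the interior of $Z$. So, w.h.p., with conditional probability at least
$c$ the corridor is shielded, meaning that no minus path in it crosses
$3Q\setminus2Q$. In $\zeta'$, the cluster of the forced circuit contains the
clusters of $\mathcal S$. If $Z$ is shielded, this cluster does not enter
$Z\cap2Q$. Its rims then follow the boundary of $Z$ throughout $2Q$, and at most
$CN$ of them are needed to cover that boundary near $Q$. So $|A(Z)|\le
CN\Sigma$. The expected number of corridors with $|A(Z)|>vt$ is therefore at most
\[
C\,\EE\big[N2^{N'};\ CN\Sigma>vt\text{ or six arms occur as above}\big]+o(1).
\]
This is small for large $v$ and $t$, which proves tightness.

Now let $\beta>2$ and $\mu(t)=\limsup_\delta\|M_Q\|_\beta/t$. By tightness and
H\"older's inequality, for every $\alpha>0$,
\[
\limsup_\delta\EE M_Q/t\le C_\alpha+\alpha\mu(t).
\]
Divide a parallelogram of side $bt$ into $b^2$ of side $t$. Its variable $M$ is
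at most the sum of theirs, and these fall into a bounded number of independent
families. Rosenthal's inequality gives
\[
\mu(bt)\le Cb^{2/\beta-1}\mu(t)+Cb\,(C_\alpha+\alpha\mu(t)),
\]
with $C$ independent of $b$ and $\alpha$. Choose $b$ large and then $\alpha$
small. We get $\mu(bt)\le\frac12\mu(t)+C$, so $\mu$ is bounded along a geometric
sequence. Any other parallelogram is a union of such ones, with $O(t/t')$ of each
side $t'\le t$. Rosenthal's inequality can instead be applied directly to a
subdivision into $b^2$ nearly equal parts, since the argument above allows sides
of bounded ratio. This gives the bound for all $t$.
\end{proof}

\subsection{Periods on the cylinder}

\begin{proposition} \label{rank}
The matrix $\Gamma^\infty$ has rank at most one.
\end{proposition}

\begin{proof}
We take limits in the order $\delta\to0$, $\ell\to\infty$, $m\to\infty$. Fix a
band of the cylinder, of height proportional to $\ell$, containing
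$n_\ell=c\ell^2$ probes. Assign each rim to a band by its highest point, or
alternatively by its lowest point. By translation invariance,
\begin{equation} \label{energy}
\sum_w(G-G^m)(z,w)=\frac1{n_\ell}\,
\EE\sum_{\kappa\text{ in the band},\ \diam P>m}A(\kappa)A(\kappa)^* .
\end{equation}
Each band contains winding circuits of both signs with probability at least $c$.
So the heights of rims have exponential tails on the scale $\ell$, and the bound
of Proposition~\ref{gram} gains a factor $e^{-c|z-w|/\ell}$. Consequently the
left side of \eqref{energy} tends to $\Gamma^\infty$.

The number of rims of diameter at least $\ell/100$ in the band has bounded
moments. By Lemma~\ref{moments}, so do their values $|A|/\ell$. For these rims it
is therefore enough to study $A/\ell$ in probability. By symmetry we again
consider plus rims.

\medskip\noindent\emph{Step 1: rims that do not wind.}
Take first the rims with $m<\diam P\le\ell/100$ that meet a given box of side
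$\ell/100$. Force a minus circuit around them, inside a box of side $\ell/10$,
and copy that box to the plane. They remain rims, with the same values of $A$.
Their total contribution to \eqref{energy} is thus at most $C\gamma(m)$.

Next take a non-winding rim of diameter at least $\ell/100$. Let $\alpha$ be
small. Outside an event of small probability, its height is at most
$\ell/\alpha$, and by (A2) it returns at no $(z;10\alpha\ell,\ell/1000)$. Then
the disc that it bounds, with a collar of width $\alpha\ell$, lies in a simply
connected polygon. This polygon can be chosen from a finite family that depends,
up to scaling, only on $\alpha$. If the right side of the rim is the outside,
force a minus circuit in the outer half of the collar. Copy the polygon to the
plane. The circuit remains a rim. By Lemma~\ref{local} and (A2), its value $A$ is
unchanged, with probability tending to one as $\ell\to\infty$. So the expected
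number of such rims with $|A|>\tau\ell$ is at most
$C_\alpha\tau^{-2}\gamma(\ell/100)$, plus a term that vanishes with $1/\ell$.

Thus non-winding rims do not contribute to the limit of \eqref{energy}. We have
also shown that, for every fixed $\alpha>0$,
\begin{equation} \label{zero}
\max\{|A|/\ell:\ P\text{ meets the band, does not wind, }
\diam P\ge\alpha\ell\}\longrightarrow0
\end{equation}
in probability.

\medskip\noindent\emph{Step 2: winding rims.}
Call a winding rim upward if its left side is above it, and downward otherwise.
Let $\nu^+$ be the intensity measure of $A/\ell$ over the upward rims with
highest point in the band. Define $\nu^-$ in the same way for downward rims and
lowest points. Both masses are bounded above. They are also bounded below,
because a plus rim separates any winding plus circuit from a disjoint winding
minus circuit. We claim that, for every $\tau>0$,
\begin{equation} \label{opposite}
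(\nu^+\otimes\nu^-)\{(v,v'):|v+v'|>\tau\}\longrightarrow0 .
\end{equation}

Let $Q$ have side $t=\alpha\ell$ and be centered at the origin. Choose two
parallelograms of side $t/1000$, within distance $t/100$ of the origin, one below
and one above the horizontal axis, at distance at least $t/1000$ from that axis.
Consider the pairs formed by an upward rim $P_1$ with highest point in the lower
one and a downward rim $P_2$ with lowest point in the upper one. Call a pair bad
if $|A(P_1)+A(P_2)|>\tau\ell$. The two rims and their values $A$ depend on
disjoint half-cylinders. By independence and translation invariance, the expected
number of bad pairs is $c\alpha^4$ times the left side of \eqref{opposite}.

The $U_x$ between the two rims are unconditioned. So, w.h.p., with conditional
probability at least $c$, no minus path between the rims crosses the annulus of
radii $t/20,t/10$. Call the pair shielded in this case. Now force a minus circuit
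in the annulus of radii $t/50,t/25$, obtaining $\zeta'$. This circuit joins the
minus cluster below $P_1$ to the one above $P_2$. For a shielded pair, the joined
cluster enters the region between the rims only inside $B(0,t/10)$.

It follows that, outside that ball, $P_1\cup P_2$ is redistributed among at most
$CN$ rims of $\zeta'$ that matter for the probes outside $Q$. These rims do not
wind, and they have diameter at least $t/10$. By Lemma~\ref{local} and (A2), the
values $a_z$ for $z\notin Q$ are unchanged, with probability tending to one.
Therefore
\[
|A(P_1)+A(P_2)|\le2M_Q(\zeta)+CN\Big(M_Q(\zeta')+\max_{\text{new rims}}|A|\Big).
\]
The law of $\zeta'$ has bounded density, so the last maximum is negligible by
\eqref{zero}. There are at most $CN^2$ pairs. By Lemma~\ref{moments} with a large
$\beta$, the expected number of shielded bad pairs is, in the limit, at most
$C_\tau\alpha^5$. The left side of \eqref{opposite} is thus asymptotically at
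most $C_\tau\alpha$. Letting $\alpha\to0$ proves \eqref{opposite}.

Along a subsequence, $\nu^+$ and $\nu^-$ converge to nonzero measures. By
\eqref{opposite}, these are concentrated at a single vector $v$ and at $-v$. The
moment bounds and \eqref{energy} show that $\Gamma^\infty$ is a multiple of
$vv^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Fix a polygon with three marked points. Along a subsequence, the functions
$F^\delta_j$ have weak-$*$ limits $F_j$ in $L^\infty(\Omega)$. Here we use the
vertices in one translation class of $\delta\HH$. Put $F=\sum\omega^jF_j$. We
first prove that
\begin{equation} \label{cr}
\bar\partial F=0\quad\text{or}\quad\partial F=0 .
\end{equation}

We need to express $\EE_z[hX]$ through cells. On $\{X=\omega^j\}$ there is a loop
through the two spokes other than the $j$-th. By Lemma~\ref{thick}, w.h.p.\ the
cut can be placed in a cell of this loop, leaving $\Omega$ at $u_j$. Untwisting
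gives
\[
\EE_z[hX]=4\,\EE\big[\omega^{j}\,a_{z\to u_j}(\kappa_\infty);\
z\in V_\infty\big]+o(1).
\]
On the right, exactly two spokes are occupied, $j$ is the index of the vacant
one, and $\kappa_\infty=(P_\infty,V_\infty)$ is the cell of the loop through
$\infty$ that contains the vacant spoke. If $D\subset C$, the term vanishes by
\eqref{action}, since $\sum d_j=0$. By Lemma~\ref{local} and (A2), replacing
$a_{z\to u_j}$ by $a_z$ costs $O(\lambda^{-2-c})$. There are $O(\lambda^2)$
probes. For bounded $g$ and every $m$, the Cauchy--Schwarz inequality gives
\begin{equation} \label{pairing}
\Big|\sum_{z\in\Lambda}g(z)\EE_z[hX]\Big|\le
4\Big(\sum_{z,w}g(z)\overline{g(w)}\,(G-G^m)(z,w)\Big)^{1/2}
+C\lambda^{-c}+o(1),
\end{equation}
where we use the diagonal entry that corresponds to $h$.

Let $s=s(\delta)\to0$ slowly. For fixed $s$, the errors $o(1)$ above concern
finitely many probes and are uniform in their weights and positions. So we can
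arrange that all these errors, summed and divided by $s$, still tend to zero. For
$g\in C_c^\infty(\Omega)$ define
\[
T_n^\pm(g)=\frac{3\theta^n}{s}\int g(z)\,\EE_z[h^\pm_nX]\,dz .
\]
Apply Lemma~\ref{expansion} with $R_{n_0}$ a small multiple of the distance from
the support of $g$ to $\partial\Omega$. Then $\theta^{n_0}/s\le Cs^{1/2}$. Moving
the finite differences onto $g$, we obtain
\[
\sum_{n<n_0}T^+_n(g)\to-3\int F\,\bar\partial g,\qquad
\sum_{n<n_0}T^-_n(g)\to-3\int F\,\partial g .
\]
Rescale by $R_n$, and write the integral in $T_n^\pm$ as an average of sums over
translates of $\Lambda$. By \eqref{pairing} and \eqref{bessel},
\[
|T^\pm_n(g)|\le C\theta^nR_n/s\le CK^{-n/2}.
\]

Suppose that \eqref{cr} fails. By the last bound, there are fixed $n,n',g,g'$
such that $T_n^+(g)$ and $T_{n'}^-(g')$ both stay away from zero along a
subsequence. Rescale by $\max(R_n,R_{n'})$, and consider the pair of probes
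$(h_n^+,h_{n'}^-)$. The horizon now tends to infinity. By \eqref{pairing} and
Proposition~\ref{gram}, letting $m\to\infty$,
\[
\limsup|T_n^+(g)|^2\le C\,\Gamma^\infty_{11},\qquad
\limsup|T_{n'}^-(g')|^2\le C\,\Gamma^\infty_{22}.
\]
So both diagonal entries of $\Gamma^\infty$ are positive. On the other hand,
rotation through $2\pi/3$ preserves $\Lambda$ and the plane model, and multiplies
the two probes by different cube roots of unity. Hence
$\Gamma_{12}=\Gamma^m_{12}=0$, and $\Gamma^\infty$ has rank two. This contradicts
Proposition~\ref{rank} and proves \eqref{cr}.

It remains to find the boundary values. Let $H_j^\delta(z)$ be the annealed
probability that a simple plus path in $\Omega$ joins the two arcs adjacent to
$u_j$ and separates $z$ from the third arc. The untwisting above, without a
probe, gives
\[
F^\delta_j\le H^\delta_j+o(1),
\]
because the rim of $\kappa_\infty$ supplies such a path, up to a global spin
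flip. The annealed box-crossing bounds and finite range make the $H^\delta_j$
equicontinuous up to the boundary, as in~\cite{smirnov}. Pass to limits $H_j$.
Each $H_j$ vanishes on the arc opposite to $u_j$. By duality and spin flip,
$\sum_jH_j=1$ on $\partial\Omega$. Since $\sum_jF_j=1$, we have
\[
0\le H_j-F_j\le\sum_kH_k-1 .
\]
So $F$ extends continuously to the boundary, with values $\sum_j\omega^jH_j$.

Thus $F$ sends $u_j$ to $\omega^j$, and each boundary arc into the corresponding
side of the equilateral triangle. Its boundary values wind once, positively,
around the triangle. By the argument principle, $F$ cannot be antiholomorphic,
and it is the conformal map of $\Omega$ onto the triangle. For $z$ on the arc
$u_1u_2$, the number $H_2(z)$ is the limiting probability of a plus crossing
between the arcs $u_1z$ and $u_2u_0$. We conclude that it equals
$|F(z)-\omega|/|\omega^2-\omega|$. This is Carleson's form of Cardy's formula.

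The limit does not depend on the subsequence, so the annealed formula holds for
polygons. A general quad can be placed between a harder and an easier polygonal
quad whose moduli are arbitrarily close to its own (see~\cite[Chapter~7]{br}).
This gives the annealed formula for all quads. The variance statement of
Proposition~\ref{rsw} gives the quenched one. \qed

\subsection{Proof of Corollary \ref{cor}}

For $n=0$ take $p_x=1/2$. For $n\ge1$, let $\xi_x$ consist of the initial spin at
$x$ and of the uniform variables used for its first $n-1$ updates. Let $\iota$
reverse the spin and replace each uniform variable $u$ by $1-u$. Then
$\sigma^{n-1}$ is a finite-range function of $\xi$ that commutes with
translations and with $\mathbb G$. It changes sign under $\iota$, outside a null
set. So $p_x=f((\sigma^{n-1}_{x+y})_{|y|\le r})$ is a symmetric environment, with
$\varepsilon=\min f$. Its annealed model is $\sigma^n$. \qed

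\section{Further models and open questions} \label{last}

\subsection{Examples}

Let $\Phi$ be any deterministic finite-range rule that commutes with $\mathbb G$
and with spin flip, and let $0<\varepsilon\le1/2$. Apply $\Phi$ a finite number
of times to fair spins, and then reverse each spin independently with probability
$\varepsilon$. Theorem~\ref{thm} applies. This includes the automata T and Q
of~\cite{cns}, for which the noise destroys the stable loops used there. It also
includes the minority rule, and the rule that replaces a spin by the product of
the seven spins in its neighborhood.

Another example is the parallel heat-bath dynamics
\[
f(\sigma)=\tfrac12\Big(1+\tanh\Big(\beta\sum_yJ_y\sigma_y\Big)\Big).
\]
Here $\beta$ is any finite inverse temperature, and $J$ is any finitely supported
$\mathbb G$-invariant coupling, ferromagnetic or not.

The quenched statement is a form of the Harris criterion. Independent percolation
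in a typical frozen environment, with symmetric short-range disorder of any
strength allowed by our definition, has the crossing probabilities of the pure
model.

\subsection{What is not proved}

We have identified crossing probabilities. The passage from these to the full
scaling limit, made in~\cite{cn} for independent spins, is not carried out here.

We used both the noise and the finite range. So the theorem does not cover general
noiseless automata, nor the final state of the continuous-time zero-temperature
dynamics on $\HH$ studied in~\cite{hn}. Spin-flip symmetry is needed to define
the twists. Models without it, such as site percolation on the square lattice,
remain out of reach of this method.

\end{document}
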